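\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\M}{\mathbb M}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cN}{\mathcal N}
\newcommand{\fB}{\mathfrak B}\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\val}{val}
\newcommand{\vir}{\mathrm{vir}}

\title[Quantum connections in all dimensions]{Frobenius structures and power operations for quantum connections in all dimensions}
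\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed symplectic Calabi--Yau manifold of dimension $2n$, and let $p$ be an odd prime at which its cohomology has no torsion. We show that the Frobenius intertwiner of the quantum connection whose leading term is the $p$-adic Gamma class is $p$-adically integral, and that it defines a Fontaine--Laffaille module when $p>n$. We also show that on every closed semi-positive symplectic manifold, and for every prime, the quantum Steenrod operation of an integral degree two class is the $p$-curvature of the quantum connection. Together these results prove a conjecture of Bai, Lee and Pomerleano, who treated $n=3$. The integrality is extracted from quantum $K$-theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Fontaine--Laffaille modules}
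For large $p$, the de Rham cohomology of a smooth proper family over $\Z_p$ has a Frobenius which is divisible by $p^i$ on the $i$-th step of the Hodge filtration. Fontaine--Laffaille modules axiomatize this structure, and mirror symmetry suggests that it is also present in quantum cohomology. Bai, Lee and Pomerleano \cite{BLP} constructed it for Calabi--Yau threefolds. They conjectured that it exists in all dimensions, and that its reduction modulo $p$ computes quantum Steenrod operations \cite[Conjecture 1.7]{BLP}. We prove this conjecture, under their standing convention that $p$ is odd.

Throughout, $(X,\omega)$ is a closed connected symplectic manifold of real dimension $2n$ with integral symplectic class. We call it Calabi--Yau if $c_1(TX)=0$; it need not be simply connected. The Novikov ring $\Lambda_{\mathbb K}$ consists of series $\sum c_\beta q^\beta$, where $\beta\in H_2(X;\Z)/\text{torsion}$ and $\omega(\beta)\ge0$, with finitely many terms below each energy. Let $\Lambda_+$ be the ideal of positive energy and let $F(q^\beta)=q^{p\beta}$. For $b\in H^2(X;\Z)$, the quantum connection is
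\[
\nabla_b=\partial_b+u^{-1}\M_b,\qquad \partial_bq^\beta=(b\cdot\beta)q^\beta,
\]
where $\M_b$ is quantum multiplication by $b$ and $|u|=2$.

Suppose $X$ is Calabi--Yau. Let $\cH^{2k}$ be the degree $2k$ part of $H^{even}(X;\Lambda_{\Z_p})[u^{\pm1}]$. Setting $u=1$ identifies $\cH^0$ with $H^{even}(X;\Lambda_{\Z_p})$. We filter it by $\Fil^i=\bigoplus_{k\le n-i}H^{2k}(X;\Lambda_{\Z_p})$, and let $\deg$ act on $H^{2k}$ by $k$. A \emph{Frobenius intertwiner} is a collection of linear maps $\Phi:F^*\cH^{2k}\to\cH^{2k}\otimes\Lambda_{\Q_p}$ such that
\begin{equation}\label{eq:horizontal}
\partial_b\Phi+u^{-1}\M_b\,\Phi=p\,\Phi\circ(u^{-1}F^*\M_b).
\end{equation}
Let $x_i$ be the Chern roots of $TX$ and let $\Gamma_p$ be Morita's Gamma function. Following \cite{BPS,BLP}, put
\[
\Gamma_p(TX)=\prod_i\Gamma_p(x_i/u),\qquad \Phi_0(u^k\alpha)=p^{n+k}u^k\,\Gamma_p(TX)\smile\alpha .
\]

\begin{thm}\label{thm:frob}
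Let $X$ be Calabi--Yau and let $p$ be a prime such that $H^{even}(X;\Z_p)$ is torsion-free. There is a unique Frobenius intertwiner $\Phi$ with $\Phi\equiv\Phi_0$ modulo $\Lambda_+$. On $\cH^0$ it has the form $\Phi=(1+A_1+\dots+A_n)\,p^{\,n-\deg}$, where $A_j$ raises cohomological degree by $2j$ and all its matrix coefficients satisfy
\begin{equation}\label{eq:main}
\val_p(A_j)\ \ge\ -\frac{p\,(j-1)}{(p-1)^2}.
\end{equation}
In particular, if $p$ is odd then $\Phi(F^*\cH^{2k})\subset p^k\cH^{2k}$ for all $k\in\Z$.
\end{thm}

\begin{cor}\label{cor:FL}
If moreover $p>n$, then $(\cH^0,\nabla,\Fil,\Phi)$ is a logarithmic Fontaine--Laffaille module. That is, $\nabla$ is Griffiths transverse, $\Phi(F^*\Fil^i)\subset p^i\cH^0$, and $\sum_ip^{-i}\Phi(F^*\Fil^i)=\cH^0$.
\end{cor}

For simply connected threefolds these are \cite[Theorem 1.1, Corollary 1.2]{BLP}. The hypothesis $p>n$ cannot be weakened to $p\ge n$. For the quintic threefold and $p=3$, the constant term of $A_3$ has valuation $-1$ by \cite[Lemma A.2]{BLP}, which is the least integer allowed by \eqref{eq:main}.

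\subsection{The reduction modulo $p$}
In the situation of Corollary \ref{cor:FL}, the divided Frobenius $1+A_1+\dots+A_n$ reduces modulo $p$ to the inverse Cartier operator $\mathcal C^{-1}$, which we extend $u$-linearly. Let $\psi_b=\nabla_b^p-\nabla_b$ be the $p$-curvature. The following analogue of Katz's formula \cite{Katz} is a formal consequence of Corollary \ref{cor:FL}.

\begin{thm}\label{thm:katz}
Under the hypotheses of Corollary \ref{cor:FL}, $\psi_b\circ\mathcal C^{-1}=\mathcal C^{-1}\circ(-u^{-1}F^*\M_b)$.
\end{thm}

Our last theorem needs no Calabi--Yau hypothesis and no assumption on torsion. Let $Q\Sigma_b$ be the quantum Steenrod operation \cite{SW}. It acts on $H^*(X;\Lambda_{\F_p})[u]\langle\theta\rangle$, where $\F_p[u]\langle\theta\rangle=H^*(B\mu_p;\F_p)$.

\begin{thm}\label{thm:steenrod}
Let $X$ be a closed semi-positive symplectic manifold, $p$ any prime, and $b\in H^2(X;\Z)$. Then $Q\Sigma_b=u^p\psi_b$.
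\end{thm}

Theorem \ref{thm:frob} and Corollary \ref{cor:FL} give part (1) of \cite[Conjecture 1.7]{BLP}, Theorem \ref{thm:katz} gives part (2), and Theorem \ref{thm:steenrod} then gives part (3).

The equality in Theorem \ref{thm:steenrod} was conjectured by Etingof and J.~H.~Lee, and first proved in an equivariant setting for Springer resolutions \cite{Lee}. For closed manifolds it was known for Calabi--Yau threefolds \cite[Theorem 1.5]{BLP}, and for $b=c_1$ on monotone manifolds, by Pomerleano and Seidel \cite[Proposition 1.7]{PS} refining work of Chen. Rezchikov \cite{Rez} proved it for Calabi--Yau manifolds and large $p$ under assumptions on the Fukaya category. Seidel \cite{Sei} proved a version in an abstract field theory framework.

\subsection{Proof method: arithmetic from quantum $K$-theory}
The construction in \cite{BLP} follows \cite{KSV} and rests on the Gopakumar--Vafa integrality theorem of Ionel and Parker \cite{IP}. We use instead the integrality of $K$-theoretic Gromov--Witten invariants. Chou and Y.-P.~Lee \cite{CL,Chou} used this source of integers to recover the integrality of genus zero Gopakumar--Vafa type invariants.

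The two-point invariants form a matrix $J^K(t,q)$ of rational functions of $t$. By the theorem of Givental and Tonita \cite{GT}, its expansion at a primitive $m$-th root of unity is governed by its expansion at $t=1$, with $q$ replaced by $q^m$. We prove a symplectic version of this (Proposition \ref{prop:local}). One then hopes that the poles of $J^K(t,q)$ and $J^K(t^p,q^p)$ at $p$-power roots of unity cancel, as they do for the hypergeometric $q$-difference equations studied by Smirnov \cite{Smi}. In general they do not, because of corrections of lower order.

The main new step removes these corrections. Adams operations give an integral matrix for each $k$ prime to $p$. After a normalization this matrix is polynomial in $k$, and the corrections vanish at $k=0$. Extrapolating to $k=0$ costs the denominators in \eqref{eq:main}. The classical factor which makes the poles cancel then converges to $\Gamma_p(TX)$.

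The proof of Theorem \ref{thm:steenrod} is independent, and uses only classical transversality and gluing. The incidence conditions at the $p$ marked points are sections of a single $S^1$-equivariant line bundle, so they contribute $\lambda^p-u^{p-1}\lambda$, where $\lambda$ is its Chern class. We show that $\lambda$ acts as $u\nabla_b$. The relation between such a class and the quantum connection goes back to Givental \cite{Giv}. A $K$-theoretic counterpart of the theorem, for quasimaps, is proved in \cite{BL}.

\subsection{Outlook}
For $p=2$ and $n\geq2$, the estimate \eqref{eq:main} gives only $\Phi(F^*\cH^0)\subset2^{2-n}\cH^0$. We do not know whether $\Phi$ is integral in that case, nor whether the constant in \eqref{eq:main} is optimal. We do not address the overconvergence conjecture of \cite{BPS} for monotone manifolds, or the comparison with the cyclotomic Frobenius proposed in \cite{BLP}.

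\subsection{Organization of the paper}
Section 2 studies $J^K$ at roots of unity. Section 3 proves Theorem \ref{thm:frob} and Corollary \ref{cor:FL}. Section 4 proves Theorem \ref{thm:katz} and recalls quantum Steenrod operations, and Section 5 proves Theorem \ref{thm:steenrod}. The appendix contains two $p$-adic estimates for characteristic classes.

\section{Gromov--Witten theory of Calabi--Yau manifolds}

In Sections 2 and 3 and in the appendix, $X$ is Calabi--Yau. We fix an energy bound and discard the terms $q^\beta$ above it, so that all sums over $\beta$ are finite.

\subsection{Conventions}
Let $H$ be the even cohomology of $X$ over a field of characteristic zero, extended over the Novikov ring when necessary. Classes in $H^{2j}$ have \emph{weight} $j$, and so do operators which raise weights by $j$. An operator is \emph{unipotent} if it is the identity plus terms of positive weight. In a Laurent series of operators in a variable $w$, a term $w^iE$ with $E$ of weight $j$ has \emph{order} $i+j$. Orders add under composition. We put $\Psi^k=k^{\deg}$.

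For a series $h(x)$ and a bundle $V$ with Chern roots $x_i$, put $h(V)=\sum_i(h(x_i)-h(0))$. Since $c_1=0$, the class $h(TX)$ does not depend on the terms of degree $\le1$ in $h$. We write $\td(x)=x/(1-e^{-x})$.

Let $\cM_k(\beta)$ be the space of genus zero stable maps with $k$ marked points $x_1,\dots,x_k$. It has complex virtual dimension $n-3+k$. Let $L_i$ be the cotangent lines and $\psi_i=c_1(L_i)$. Define $\Pi$ by
\[
(\Pi(u,q)\alpha,\gamma)=(\alpha,\gamma)+\sum_{\beta\ne0}q^\beta\int_{[\cM_2(\beta)]^{\vir}}\frac{\ev_1^*\alpha\;\ev_2^*\gamma}{-u-\psi_1},
\]
and let $J^H$ be its adjoint for the Poincar\'e pairing. Both are unipotent, and their weight $j$ parts are proportional to $u^{-j}$. The divisor equation and the topological recursion relation give
\begin{equation}\label{eq:Pi}
\partial_b\Pi+u^{-1}\M_b\Pi=u^{-1}\Pi\,(b\smile\cdot).
\end{equation}
For the genus zero axioms, and for the agreement of the virtual three-point invariants with those defined by pseudocycles, see \cite{Hir}.

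\subsection{Virtual classes}
Let $\mathfrak M_k$ be the smooth stack of nodal genus zero curves with $k$ marked points, whose components are labelled by degrees, those of degree zero being stable. The inertia stack $I\cM_k(\beta)$ parametrizes stable maps $v:C\to X$ with an automorphism $g$. A \emph{sector} is the part of it lying over one component of $I\mathfrak M_k$. If $W=\sum W_\lambda$ is the eigenspace decomposition of a virtual bundle on a sector, put
\[
\ch_gW=\sum_\lambda\lambda\ch W_\lambda,\qquad 
\Td_gW=\td(W_1)\prod_{\lambda\ne1}\ \prod_{\text{roots }x\text{ of }W_\lambda}\frac1{1-\lambda^{-1}e^{-x}}.
\]
Let $\pi$ denote the universal curve, and let $T^{\vir}=R\pi_*v^*TX+T\mathfrak M_k$. The next proposition collects the foundations that we use. For projective $X$ it is standard; see \cite{GT,Ton}.

\begin{prop}\label{prop:vir}
\leavevmode
\begin{enumerate}
\item Each sector has a rational virtual class. It is the virtual class of the space of maps from the quotient curves $C/\langle g\rangle$, over the corresponding component of $I\mathfrak M_k$.
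\item Let $\mathfrak S'\to\mathfrak S$ be a proper Deligne--Mumford morphism of smooth stacks of domains, under which the family of curves pulls back. If it has degree $\delta$, the virtual class over $\mathfrak S'$ pushes forward to $\delta$ times the one over $\mathfrak S$. If it is the inclusion of a divisor, the push-forward is the cap product with that divisor. For curves glued from two families at a node, the virtual class is the pull-back of the product class by the diagonal of $X$.
\item For any product $V$ of the $L_i$ and of pull-backs of classes in $K^0(X)$, the number
\[
\chi(\cM_k(\beta),V):=\int_{[I\cM_k(\beta)]^{\vir}}\ch_g(V)\Td_g(T^{\vir})
\]
is an integer.
\item The algebraic Lefschetz--Riemann--Roch formula computes the index bundles $R\pi_*E$ of equivariant complex vector bundles $E$ on these families of curves.
\end{enumerate}
\end{prop}

\begin{proof}
We use the global Kuranishi charts of \cite{AMS1,AMS2,HS}, which have the following form. The stack of domains is presented as $[B/G_\C]$, with $B$ smooth and $G$ compact. The thickening $\mathcal T$ consists of solutions $v:C_b\to X$, $b\in B$, of $\bar\partial v+e=0$. Here $e$ lies in a finite dimensional $G$-representation $W$ of perturbations, large enough to make the equation regular. The map $\mathcal T\to B$ is a topological submersion. The moduli space is the quotient by $G$ of the zero set of $(e,\sigma)$, where the slice $\sigma:\mathcal T\to G_\C/G\cong\mathfrak g$ is $G$-equivariant, and $G_\C$-equivariant on $\{e=0\}$. The Thom class of this section defines the virtual class. The comparison of charts in those papers applies to any family of genus zero curves over such a base: two slices are joined by geodesics in $G_\C/G$, two spaces $W,W'$ are compared inside $W\oplus W'$, and two presentations are compared on their fiber product.

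For (1), the fixed locus $\mathcal T^g$ is a chart of this form for the $g$-invariant maps. Its base is $B^g$, its group is the centralizer $Z(g)$, its perturbations are $W^g$, and its slice takes values in $(G_\C/G)^g=Z(g)_\C/Z(g)$. Replace $W^g$ by perturbations pulled back from the quotient curves and supported away from the branch points. The solutions are then exactly the pull-backs of solutions on the quotients.

For (2), the base change of $\mathcal T$ is a chart over $\mathfrak S'$. As $\mathcal T\to B$ is a submersion, the first two claims reduce to the same claims on the base. For the third, choose $W$ so that evaluation at the node is a submersion.

For (3), a chart can be stabilized and smoothed to a stably almost complex orbifold chart with virtual tangent bundle $T^{\vir}$. The $K$-theoretic invariant of \cite{AMS2} is the index of its Dirac operator, twisted by $V$ and by the Koszul complex of the section. Kawasaki's theorem \cite{Kaw} expresses this integer as a sum over the $\mathcal T^g$. There the Koszul complex contributes the Thom class of the fixed part of the obstruction bundle, divided by $\Td_g$ of that bundle. This gives the stated integral.

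For (4), a connection makes $E$ fiberwise holomorphic. After an ample twist it is generated by sections and has no $H^1$. Frames of its space of sections define a continuous equivariant map to the smooth variety of pairs consisting of $b$ and a holomorphic map from $C_b$ to a Grassmannian. Both $E$ and $R\pi_*E$ are pulled back from algebraic objects under this map.
\end{proof}

\subsection{The $K$-theoretic two-point operator}
Let $\lambda$ denote the eigenvalue of $g$ on $L_1$. Define
\begin{equation}\label{eq:JK}
J^K(t,q)\gamma=\gamma+\sum_{\beta\ne0}q^\beta\,\td(X)^{-1}\ev_{1*}\Big(\frac{\Td_g(T^{\vir})\,\ev_2^*\gamma}{1-t\lambda e^{\psi_1}}\cap[I\cM_2(\beta)]^{\vir}\Big).
\end{equation}
We describe the sectors using the terminology of \cite{GT}. A node fixed by $g$ is \emph{balanced} if $g$ fixes its smoothing parameter. A \emph{chain node} is one separating $x_1$ from $x_2$. A \emph{$\zeta$-stem} is a two-pointed sector with $\lambda=\zeta^{-1}$ whose chain nodes are all balanced. An \emph{arm} is a one-pointed sector with $\lambda\ne1$.

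\smallskip
(a) A two-pointed sector is a string of stems glued at unbalanced nodes. Following the fixed points of $g$ from $x_1$, we see that an arm is either a stem with $x_2$ forgotten, or a stem glued to a one-pointed sector at an unbalanced node.

(b) A $1$-stem, or a one-pointed sector with $\lambda=1$, consists of a \emph{root} $C_0$, on which $g$ is the identity, with $k\ge0$ arms attached.

(c) Let $\zeta$ have order $m>1$. In a $\zeta$-stem, let $\tilde C_0$ be the maximal connected subcurve containing $x_1,x_2$ on which $g^m$ is the identity. The rest of the curve consists of, say, $k$ free $\mu_m$-orbits of arms for $g^m$. Dividing $\tilde C_0$ by $\mu_m$ and keeping one arm from each orbit gives a $1$-stem of class $\beta/m$, with the same quotient curve. More precisely, ordered choices of representatives of the orbits form an \'etale cover of the $\zeta$-stem of degree $m^kk!$. This cover maps properly to the $1$-stem, with degree $m^{k-1}k!$ because $\tilde C_0\to C_0$ has automorphism group $\mu_m$. By Proposition \ref{prop:vir}, integrals over $\zeta$-stems can therefore be computed on $1$-stems, with a factor $1/m$. The classes $\psi_1,\psi_2$ and the divisors of chain nodes on the $1$-stem are $m$ times those on the $\zeta$-stem.

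\begin{lemma}\label{lem:JK}
\leavevmode
\begin{enumerate}
\item For some $N_0$, a power of $1-t^{N_0}$ times $J^K$ is a polynomial in $t$ whose coefficients preserve $\ch K^0(X)$.
\item At every root of unity $\zeta$, the series $J^K(\zeta e^w,q)$ is unipotent and has only terms of order $\ge0$. The order zero part of $J^K(e^w,q)$ is $J^H(w,q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Euler pairing on $K^0(X)/\text{torsion}$ is unimodular. By Proposition \ref{prop:vir}(3), the Taylor coefficients of $J^K$ at $t=0$ therefore preserve $\ch K^0(X)$. Since $J^K$ is rational with poles only at roots of unity, (1) follows.

For a sector put $\epsilon=n-1-\mathrm{vdim}_\C$. In (b), with $l$ marked points, $\epsilon=2-l+\sum\epsilon(\text{arms})$. Gluing at an unbalanced node gives $\epsilon=\epsilon_1+\epsilon_2+1$, and (c) preserves $\epsilon$. By induction on energy, $\epsilon\ge0$ for all one- and two-pointed sectors. The map $\ev_{1*}$ raises weights by $1+\epsilon$, and the terms $w^i\psi_1^l$ of the kernel in \eqref{eq:JK} have $i+l\ge-1$. This proves the first claim of (2).

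The order zero part at $\zeta=1$ comes from $1$-stems with $\epsilon=0$, with the kernel replaced by $1/(-w-\psi_1)$ and $\Td_g$ by its constant term. The identity sector gives $J^H$. Any other such stem has an arm with $\epsilon=0$, so it suffices to show that $\ev_{1*}$ kills the virtual class of such an arm. By (a) and (c), this push-forward is a multiple of that of a $1$-stem of smaller energy with $\epsilon=0$. If that stem has arms, we conclude by induction. Otherwise it is some $\cM_2(\beta')$ with $\beta'\ne0$, and $\ev_{1*}[\cM_2(\beta')]^{\vir}=0$ by the fundamental class axiom.
\end{proof}

\subsection{Expansion at roots of unity}
Let $\zeta$ have order $m$, and suppose given a power series $f_\lambda(x)$ for each $\lambda\in\mu_m$. We regularize $\sum_{i\ge1}f_{\zeta^i}(x-iw)$ as
\begin{equation}\label{eq:sum}
(\Sigma f)_\zeta(x,w)=\big(1-e^{-Nw\partial_x}\big)^{-1}\sum_{i=1}^Nf_{\zeta^i}(x-iw),\qquad m\mid N .
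\end{equation}
This is $w^{-1}$ times a power series in $x,w$. Up to a series in $w$ alone, it is the unique such solution of the difference equation implicit in \eqref{eq:sum}, and it is independent of $N$. Changing the $f_\lambda$ by constants affects only its terms of degree $\le1$ in $x$. Put
\[
\ell_\lambda(x)=\log\frac{1-\lambda e^{-x}}{1-\lambda}\quad(\lambda\ne1),\qquad \ell_1(x)=-\log\td(x),
\]
so that $\sum_{\lambda\in\mu_m}\ell_\lambda(x)=\ell_1(mx)$. Let $\vartheta_\zeta=(\Sigma\ell)_\zeta$ and $\Theta_\zeta(w)=\exp\vartheta_\zeta(TX,w)$. As $c_1=0$, all terms of $\Theta_\zeta-1$ have weight $\ge2$ and order $\ge1$. Define
\[
D^\varepsilon(w,q)=\Psi^\varepsilon\,\Theta_1(\varepsilon w)J^K(e^{\varepsilon w},q)\,(\Psi^{\varepsilon})^{-1}.
\]
This is obtained from $D^1$ by multiplying its order $r$ part by $\varepsilon^r$. It therefore makes sense for $\varepsilon=0$, and $D^0=J^H$ by Lemma \ref{lem:JK}.

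\begin{prop}[cf.\ \cite{GT}]\label{prop:local}
If $\zeta$ has order $m$, then
\[
\Theta_\zeta(w)\,J^K(\zeta e^w,q)=D^m(mw,q^m)\,R_\zeta(w,q),
\]
where $R_\zeta$ is unipotent and has no pole at $w=0$.
\end{prop}

We need some notation for the proof. On a stem put $a=-\psi_1$ and $z=\psi_2$. Each splitting of the degree gives a smooth divisor $\iota_D:D\to\text{stem}$ of curves with a chain node. These divisors meet transversally, and $z-a=\sum D$. On $D$, let $z_D$ be the class $z$ of the piece containing $x_1$, and $a_D$ the class $a$ of the other piece. The normal bundle of $D$ has Chern class $a_D-z_D$. In the following formulas, classes from $X$ under $\iota_{D*}$ are evaluated at the node. For $\varphi\in H[[s,s']]$ with $\varphi(s,s)=1$, and for $f\in H[[s]]$, put
\begin{gather*}
[\varphi]=\prod_D\Big(1+\iota_{D*}\frac{\varphi(z_D,a_D)-1}{a_D-z_D}\Big),\\
\fd f=\ev_2^*f(z)-\ev_1^*f(a)+\sum_D\iota_{D*}\frac{f(z_D)-f(a_D)}{a_D-z_D}.
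\end{gather*}
The self-intersection formula gives $[\varphi\varphi']=[\varphi][\varphi']$ and
\begin{equation}\label{eq:expd}
\exp\fd f=\ev_2^*e^{f(z)}\cdot\ev_1^*e^{-f(a)}\cdot[e^{f(s)-f(s')}].
\end{equation}
Let $T^\circ=T^{\vir}-\sum_D(\cO(D)-\cO)$, so that $\Td_gT^{\vir}=\Td_gT^\circ\cdot[\td(s'-s)]$. For a class $\Xi$ on the $1$-stems, put
\[
\langle\Xi f\rangle=\sum_{\beta\ne0}q^\beta\td(X)^{-1}\ev_{1*}\big(\Td_g(T^\circ)\,\Xi\,\ev_2^*f(z)\cap[\text{$1$-stems of class }\beta]^{\vir}\big).
\]
On $D$, the class $T^\circ$ is the sum of the classes $T^\circ$ of the two pieces, minus $TX$, plus a trivial line. By Proposition \ref{prop:vir}(2), inserting $\sum_D\iota_{D*}$ therefore turns a bracket into a composition of two brackets. Let
\[
\cL=\Big\{f(w)+\Big\langle\frac f{a-w}\Big\rangle:\ f\in H[[s]]\Big\}.
\]

\begin{lemma}\label{lem:chain}
The space $\cL$ is a module over power series in $w$. For all $\varphi$ and $f$ it contains
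\begin{equation}\label{eq:twisted}
f(w)+\Big\langle[\varphi]\,\frac{\varphi(w,a)}{a-w}\,f\Big\rangle ,
\end{equation}
where the coefficients of $\varphi(w,a)$ are pulled back by $\ev_1$.
\end{lemma}

\begin{proof}
Write $w=a-(a-w)$ and $a=z-\sum D$. This shows that $w$ times the element of $\cL$ defined by $f$ is the element defined by $sf-\langle f\rangle$. The first claim follows by continuity.

Put $\varrho(s,s')=(\varphi(s,s')-1)/(s'-s)$ and $(Pf)(s)=\langle\varrho(s,a)f\rangle$. Let $f'=\sum_{i\ge0}P^if$, a finite sum because $P$ raises energy. Expanding $[\varphi]$, we find that \eqref{eq:twisted} equals
\[
f(w)+\big\langle\big(\varrho(w,a)+\tfrac1{a-w}\big)f'\big\rangle=f'(w)+\big\langle\tfrac{f'}{a-w}\big\rangle.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
\emph{Step 1: reduction to stems.} Fix $\gamma$. Let $h(w)$ be $\gamma$ plus the contribution to $J^K(\zeta e^w)\gamma$ of the sectors with $\lambda\ne\zeta^{-1}$. It has no pole. Any other sector is a $\zeta$-stem, or a $\zeta$-stem glued to a sector with eigenvalue $\lambda'\ne\zeta^{-1}$. The smoothing of the gluing node contributes $1/(1-\zeta e^z\lambda'e^{\psi'})$ to $\Td_g$, and this is the kernel of the second piece at $t=\zeta e^z$. Hence
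\begin{equation}\label{eq:rec}
J^K(\zeta e^w)\gamma=h(w)+\sum_\beta q^\beta\td(X)^{-1}\ev_{1*}\Big(\frac{\Td_g(T^{\vir})\ev_2^*h(z)}{1-e^{w-a}}\cap[\text{$\zeta$-stems}]^{\vir}\Big).
\end{equation}
For $\zeta=1$ this is \eqref{eq:twisted} with $\varphi=\td(s'-s)$. Thus $J^K(e^w)H[[w]]\subset\cL$. Equality holds, because $J^K$ and the parametrization of $\cL$ are both the identity modulo $\Lambda_+$.

\emph{Step 2: the class $\Td_g$ on a $\zeta$-stem, $m>1$.} We work on the cover in (c), and mark objects of the corresponding $1$-stem by a prime. For a bundle $W'$ there, let $\Ind W'$ have $\mu$-eigenbundle $W'_{\mu^m}$. From $\prod_{\mu^m=\lambda}(1-\mu^{-1}e^{-x})=1-\lambda^{-1}e^{-mx}$ we get
\begin{equation}\label{eq:ind}
\Td_g\Ind W'=m^{-\operatorname{rank}W'_1}\,\Psi^m\Td_{g'}W'.
\end{equation}
Let $E=v^*TX-\omega_C(x_1+x_2)^{-1}$. Then $T^{\vir}$ is $R\pi_*E$ plus the push-forward of the smoothing line from the locus of nodes, and $T^\circ$ is obtained by omitting the chain nodes. The remaining nodes and the arms come in free $\mu_m$-orbits, so their contributions are induced at the level of Chern characters. Moreover $E|_{\tilde C_0}$ is pulled back from $C_0$. Hence
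\[
T^\circ=\Ind T^{\circ\prime}+\Delta,\qquad \Delta=R\pi_*(E|_{\tilde C_0})-\Ind R\pi_*(E|_{C_0}).
\]
Here $\Delta_1=0$, and $\Delta_\lambda$ is the $\lambda$-eigenbundle of $R\pi_*(E|_{\tilde C_0})$ minus its invariant part.

If $m\nmid r$, the fixed points of $g^r$ on $\tilde C_0$ are $x_1$, $x_2$ and the chain nodes. At these points $E=TX-1$. Put $f_r(s)=1/(1-\zeta^re^s)$. The Lefschetz factors at $x_1$ and $x_2$ are $1-f_r(a)$ and $f_r(z)$. At a chain node the factor is
\[
\frac{1-e^{z_D-a_D}}{(a_D-z_D)(1-\zeta^re^{z_D})(1-\zeta^{-r}e^{-a_D})}=\frac{f_r(z_D)-f_r(a_D)}{a_D-z_D}.
\]
So $\ch_{g^r}R\pi_*(E|_{\tilde C_0})=\ev_1^*\ch(TX-1)+\fd\big(\ch(TX-1)f_r\big)$. Multiply by $(\zeta^{rk}-1)/m$ and sum over $0<r<m$. For $0<k<m$ this gives
\[
\ch\Delta_{\zeta^{-k}}=-\ev_1^*\ch(TX-1)-\fd\Big(\ch(TX-1)\,\frac{e^{-ks}-e^{-ms}}{1-e^{-ms}}\Big).
\]
Now $\Td_g\Delta=\prod_k(1-\zeta^k)^{n-1}\exp\big(-\ell_{\zeta^k}(\Delta_{\zeta^{-k}})\big)$. Since $\fd$ preserves degrees, we obtain
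\begin{equation}\label{eq:Delta}
\Td_g\Delta=m^{n-1}\,\ev_1^*\frac{\td(X)}{\Psi^m\td(X)}\,\exp\fd\rho .
\end{equation}
Here $\rho(s)$ is, up to a scalar power series, the value on $TX$ of
\[
\sum_{k=1}^{m-1}\frac{e^{-ks\partial_x}-e^{-ms\partial_x}}{1-e^{-ms\partial_x}}\,\ell_{\zeta^k}(x)=\vartheta_\zeta(x,s)-\vartheta_1(mx,m^2s).
\]

\emph{Step 3: comparison.} Substitute \eqref{eq:ind} and \eqref{eq:Delta} into \eqref{eq:rec}, and pass to $1$-stems by (c). This divides $a$, $z$ and $D$ by $m$. Then move $\Psi^m$ across $\ev_{1*}$, which divides them by $m$ once more. On a stem of virtual dimension $d$, the powers of $m$ are $m^{-d}$ from \eqref{eq:ind}, $m^{n-1}$ from \eqref{eq:Delta}, $m^{-1}$ from (c), and $m^{d-n}$ from $\ev_{1*}$. Their product is $m^{-2}$. With $w'=m^2w$, the kernel becomes
\[
\frac{m^{-2}}{1-e^{(w'-a)/m^2}}=\frac{\td((a-w')/m^2)}{a-w'}.
\]
Put
\begin{gather*}
U(s)=\Psi^{-m}e^{\rho(s/m^2)},\qquad f(s)=U(s)\,\Psi^{-m}h(s/m^2),\\
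\varphi(s,s')=U(s)\,U(s')^{-1}\td((s'-s)/m^2),
\end{gather*}
where $\Psi^{-m}$ denotes the inverse of $\Psi^m$. By \eqref{eq:expd}, the series $U(w')\Psi^{-m}J^K(\zeta e^w)\gamma$ is exactly \eqref{eq:twisted}, in the variable $w'$ and with $q^m$ in place of $q$ in the bracket. By Lemma \ref{lem:chain} and Step 1, it lies in $J^K(e^{w'},q^m)H[[w']]$. Up to a scalar unit, $e^{\rho(w)}$ is $\Theta_\zeta(w)$ divided by the class $\Psi^m\Theta_1(m^2w)$. This proves the formula with $R_\zeta$ regular. It is unipotent because the other factors are.
\end{proof}

\section{The A-model Fontaine--Laffaille modules}

Fix $p$ as in Theorem \ref{thm:frob} and put $\kappa=p/(p-1)^2$.

\subsection{Integral structures}
Let $K$ be the $\Z_p$-span of $\ch K^0(X)$. By Poincar\'e duality, all of $H^*(X;\Z_p)$ is torsion-free, so the Atiyah--Hirzebruch spectral sequence degenerates at $p$. We can therefore choose a basis of $K$ whose leading terms form a homogeneous basis of $H^{even}(X;\Z_p)$. We write operators as matrices in this basis. An entry has \emph{gap} $j$ if the leading weights of its two basis vectors differ by $j$. A series has order $\ge r$ exactly when its gap $j$ entries are $O(w^{r-j})$ for all $j$. If it has order $\ge0$, the coefficients of $w^{-j}$ in its gap $j$ entries form the matrix of its order zero part in the basis of leading terms.

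For $N=p^s$ put
\[
\eta=t^N-1,\qquad \xi=\eta/(t-1),\qquad O=\Z_p[[t-1]].
\]
Let $\mathbb A$ be the ring of Laurent series $\sum f_i\eta^i$ with $f_i\in\Q_p[t]$ of degree $<N$. It is the product of the completions of $\Q_p(t)$ at the $N$-th roots of unity. Thus an element of $\mathbb A$ is a Galois-compatible family of Laurent series in $w=\log(t/\zeta)$, for $\zeta\in\mu_N$. Note that $Nw=\log(1+\eta)$. The elements with all $f_i\in\Z_p[t]$ form the subring $O[1/\eta]$, and we call them \emph{integral}.

Let $\cG$ be the group of unipotent matrices over $\mathbb A$, with Novikov coefficients, which have order $\ge0$ at every $\zeta$. Let $\cG_+$ be the subgroup of matrices without poles. The matrices equal to $1$ up to terms of order $\ge n$ form a normal subgroup $\cG_n$. Since gaps are at most $n$, we have $\cG_n\subset\cG_+$.

Each $Y\in\cG$ factors uniquely as $Y_-Y_+$, where $Y_+\in\cG_+$ and $Y_--1$ involves only negative powers of $\eta$. Indeed, the gap $j$ parts are determined recursively by
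\begin{equation}\label{eq:birkhoff}
Y_{-,j}+Y_{+,j}=Y_j-\sum_{0<i<j}Y_{-,i}Y_{+,j-i}.
\end{equation}
The factor $Y_-$ depends only on the coset $Y\cG_+$, and it is integral if $Y$ is.

\subsection{Removing the $K$-theoretic corrections}
Below, $m$ always denotes the order of $\zeta$.

\begin{prop}\label{prop:pure}
For all large $N$ there is $J_N\in\cG$ with the following properties.
\begin{enumerate}
\item At each $\zeta\in\mu_N$, $J_N$ is $\Theta_\zeta(w)^{-1}J^H(mw,q^m)$ times a unipotent matrix without pole.
\item For $j\geq1$, its gap $j$ entries are $\sum_{i=1}^jf_i\eta^{-i}$, where the polynomials $f_i$ satisfy $\val_p(f_i)\ge-\kappa(j-i)$.
\end{enumerate}
\end{prop}

\begin{proof}
Define $Y(k)\in\cG$ by the local expansions
\[
Y(k)_\zeta=\Theta_\zeta(w)^{-1}D^{km}(mw,q^m),
\]
and set $J_N=Y(0)_-$. Then (1) holds. The coefficient of $k^r$ in $Y(k)$ has order $\ge r$. By \eqref{eq:birkhoff}, the same is true for $Y(k)_-$. So the coefficient $f_i(k)$ of $\eta^{-i}$ in a gap $j$ entry of $Y(k)_-$ is a polynomial in $k$ of degree at most $j-i$.

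Let $k$ be a positive integer prime to $p$. Then $\Psi^k$ is an automorphism of $K$. For large $N$, the element $1-t^{kN_0}$ divides $\eta$ in $O$. By Lemma \ref{lem:JK}, the matrix $\Psi^kJ^K(t^k,q)\Psi^{-k}$ is therefore an integral element of $\cG$. Define $C_k\in\cG$ by
\begin{equation}\label{eq:Ck}
(C_k)_\zeta=\Theta_\zeta(w)^{-1}\cdot\Psi^k\Theta_{\zeta^k}(kw)\Psi^{-k}.
\end{equation}
Proposition \ref{prop:local} at $\zeta^k$, conjugated by $\Psi^k$, gives
\[
C_k\,\Psi^kJ^K(t^k,q)\Psi^{-k}\in Y(k)\,\cG_+ .
\]
By Lemma \ref{lem:Ck}, $C_k$ is integral modulo $\cG_n$ for large $N$. Hence $Y(k)_-$ is integral.

Let $k_0<k_1<\cdots$ be the positive integers prime to $p$, and take $N$ large enough for $k_0,\dots,k_n$. If $f$ has degree at most $r\le n$, then
\[
f(0)=\sum_{i=0}^rf(k_i)\prod_{l\ne i,\ l\le r}\frac{k_l}{k_l-k_i}.
\]
We have $k_l\equiv k_i$ modulo $p^{e+1}$ exactly when $l\equiv i$ modulo $(p-1)p^e$. So each denominator has valuation at most $\sum_{e\ge0}\lfloor r/((p-1)p^e)\rfloor\le\kappa r$. Applying this to the $f_i(k)$ proves (2).
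\end{proof}

\subsection{The Frobenius structure}
For $j\ge1$, let $\fB_j$ be the $O$-span of the elements $c\,\eta^{-j}\xi^r$, with $r\ge0$ and $c\in\Q_p$, such that
\begin{equation}\label{eq:B}
\val_p(c)\ge-\kappa r\quad\text{if }r<j,\qquad \val_p(c)\ge-\kappa(r-1)\quad\text{if }r\ge j .
\end{equation}
Then $\fB_j\subset\fB_{j+1}$ and $\fB_j\fB_{j'}\subset\fB_{j+j'}$; for the latter, note that $r+r'\ge j+j'$ forces $r\ge j$ or $r'\ge j'$. So the unipotent matrices with gap $j$ entries in $\fB_j$ form a subgroup $\fB\subset\cG$. Since $\eta^{-i}=(t-1)^{j-i}\eta^{-j}\xi^{j-i}$, it contains $J_N(t,q)$ and $J_{N/p}(t^p,q^p)$.

\begin{lemma}\label{lem:leading}
Let $N\ge p^2$, and suppose $f\in\fB_j$ has no pole at the roots of $\xi$. Then the coefficient of $w^{-j}$ in $f$ at $t=1$ has valuation $\ge-\kappa(j-1)$.
\end{lemma}

\begin{proof}
Write $\eta^jf=f_0+f_1$, collecting the terms with $r<j$ and with $r\ge j$ respectively. The coefficient in question is the value of $(f_0+f_1)/\xi^j$ at $t=1$. By hypothesis, $\xi^j$ divides $f_0$ in $O[1/p]$. The coefficients of $f_0$ have valuation $\ge-\kappa(j-1)$. So do those of $f_0/\xi^j$, because $\xi$ is nonzero modulo $p$. As $\xi(1)=N$, a term of $f_1$ contributes valuation at least $-\kappa(r-1)+(r-j)\val_p(N)$. This is $\ge-\kappa(j-1)$, since $\kappa\le2$.
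\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frob}]
Set $u=1$ and define
\[
A=\Pi(1,q)\,\Gamma_p(TX)\,\Pi(p,q^p)^{-1}=1+A_1+\dots+A_n .
\]
By \eqref{eq:Pi},
\begin{equation}\label{eq:A}
\partial_bA+\M_bA=A\,F^*\M_b .
\end{equation}
Hence $\Phi=A\,p^{n-\deg}$ satisfies \eqref{eq:horizontal} on $\cH^0$. We extend it by $\Phi(u^k\alpha)=p^ku^k\Phi(\alpha)$. Its leading term is $\Phi_0$. If $Zq^\beta$ is a term of lowest energy in the difference of two solutions, then \eqref{eq:horizontal} with $b=[\omega]$ gives $\omega(\beta)Z+[\omega]Z-pZ[\omega]=0$. Cup product with $[\omega]$ is nilpotent and $\omega(\beta)>0$, so $Z=0$. This proves uniqueness.

Lemma \ref{lem:C} provides $C\in\fB$ which agrees with $\Theta_{\zeta^p}(pw)^{-1}\Theta_\zeta(w)$ at each $\zeta\ne1$, up to terms of order $\ge n$. Consider
\[
Z_N=J_{N/p}(t^p,q^p)^{-1}\;C\;J_N(t,q)\ \in\ \fB .
\]
Let $\zeta\ne1$, so that $\zeta^p$ has order $m/p$. By Proposition \ref{prop:pure}, up to right multiplication by regular unipotent matrices,
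\[
J_N(t,q)=\Theta_\zeta(w)^{-1}J^H(mw,q^m),\qquad J_{N/p}(t^p,q^p)=\Theta_{\zeta^p}(pw)^{-1}J^H(mw,q^m).
\]
The factors $\Theta$ cancel against $C$, and then the factors $J^H$ cancel. The error has order $\geq n$ and so has no pole. Therefore $Z_N$ has no pole at $\zeta$.

At $t=1$, the order zero part of $Z_N$ is $J^H(pw,q^p)^{-1}\Gamma^{(N)}J^H(w,q)$, where $\Gamma^{(N)}$ is the order zero part of $C$. By Lemma \ref{lem:leading}, its weight $j$ coefficients have valuation $\ge-\kappa(j-1)$. By Lemma \ref{lem:C}, $\Gamma^{(N)}$ tends to $\Gamma_p(TX)|_{u=w}$ as $N\to\infty$. At $w=1$ the limit of the order zero parts is thus the Poincar\'e adjoint of $A$. The Poincar\'e pairing is unimodular over $\Z_p$ and the energy bound was arbitrary, so \eqref{eq:main} follows.

The component of $\Phi$ from $H^{2k}$ to $H^{2k+2j}$ is $p^{n-k}A_j$, and $n-k\ge j$. For odd $p$ we have $\kappa\le3/4$, so this component is integral.
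\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FL}]
If $j\le n<p$, then $\kappa(j-1)\le p(p-2)/(p-1)^2<1$. So $A$ is integral, and it is an automorphism of $\cH^0$ because it is unipotent. Both divisibility conditions follow from $\Phi=A\,p^{n-\deg}$. Griffiths transversality holds because $\M_b$ has weight one.
\end{proof}

\section{Structures on the mod $p$ quantum connection}

\subsection{Katz's formula}
\begin{proof}[Proof of Theorem \ref{thm:katz}]
Set $u=1$. By \eqref{eq:A}, $\mathcal C^{-1}=A\bmod p$ intertwines $\partial_b+F^*\M_b$ with $\nabla_b$. Modulo $p$, the derivation $\partial_b$ commutes with $F^*\M_b$ and satisfies $\partial_b^p=\partial_b$. The $p$-curvature of $\partial_b+F^*\M_b$ is therefore $(F^*\M_b)^p-F^*\M_b$. The first term has weight $p>n$, so it vanishes.
\end{proof}

\subsection{Quantum Steenrod operations}\label{ss:qst}
From now on $X$ is only assumed to be semi-positive, and the integrality of $[\omega]$ is not used. Let $S^1$ act freely on $B=S^{2r+1}$, with $r$ large, and on $\PP^1$ by rotation. Put $u=c_1^{S^1}(T_0\PP^1)$. This is the sign convention for which quantum Steenrod operations commute with $\nabla$, as in \cite{SW}.

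Choose a compatible almost complex structure $J$, and an $S^1$-equivariant family $(\nu_e)_{e\in B}$ of inhomogeneous terms, supported away from $0$, $\infty$ and the unit circle. Let
\[
\cN_\beta^\circ=\{(e,v):\ v:\PP^1\to X,\ [v]=\beta,\ \bar\partial_Jv=\nu_e\},\qquad \ev(e,v)=(e,v(0),v(\infty)).
\]
The action on $B$ is free, so equivariance places no restriction on an individual $\nu_e$. On the universal moduli space, evaluation at distinct points of $\PP^1$ is a submersion. The usual transversality results \cite{MS,RT} therefore hold for generic choices.

Let $L$ be a line bundle with $c_1(L)=b$, and let $D\subset X$ be the zero set of a transverse section $\sigma$. The $q^\beta$ coefficient of $Q\Sigma_b$ is the correspondence, with input at $0$, given modulo $p$ by the pseudocycle
\begin{equation}\label{eq:qst}
\ev:\{(e,v)\in\cN^\circ_\beta:\ v(\zeta)\in D\text{ for all }\zeta\in\mu_p\}/\mu_p\longrightarrow B/\mu_p\times X\times X .
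\end{equation}
This is the definition of \cite{SW} and \cite[\S4.4]{BLP}, for a particular choice of $\mu_p$-equivariant perturbation and of cycle dual to $b$.

\section{$p$-curvature and power operations}

\subsection{A compactification with an integral fundamental class}
Take the Gromov compactification of $\cN_\beta^\circ$, with marked points over $0$ and $\infty$. To a stable map associate $e$, the two evaluation points, and the $2$-current in $\PP^1\times X$ given by its graph together with its bubbles. Give currents a negative Sobolev norm. The image $\cN_\beta$ of this continuous map is a compact metric space with a free $S^1$-action, containing $\cN^\circ_\beta$ as an open set. A point of $\cN_\beta$ determines the principal component $v$, the bubble points in $\PP^1$, and the homology class of each bubble tree.

Replace each bubble tree by its underlying simple tree, with multiplicities. Trees at different points can be treated independently, by the submersivity noted above. By semi-positivity and the standard dimension count \cite[Chapter 6]{MS}, the boundary $\cN_\beta\setminus\cN_\beta^\circ$ is covered by countably many manifolds, on which each tree costs the following codimension:
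\begin{equation}\label{eq:codim}
\text{at least $2$ always,}\qquad\text{at least $4$ if it sits at a prescribed point other than $0,\infty$.}
\end{equation}
The covering maps are locally Lipschitz. So the boundary has Hausdorff dimension, and hence covering dimension, at most $\dim\cN_\beta^\circ-2$. It follows that $\cN_\beta$ has a fundamental class in integral Borel--Moore homology, which pushes forward to the class of the pseudocycle. The same holds for its quotients by $S^1$ and $\mu_p$.

We will use the following consequence. Let $Z$ be the zero set of a section of a complex vector bundle on one of these spaces. Suppose that the section is topologically transverse on the open stratum, and that $Z$ meets the boundary in a set of dimension at most $\dim Z^\circ-2$, where $Z^\circ$ is its part in the open stratum. Then
\begin{equation}\label{eq:euler}
[Z]\text{ is the cap product of the fundamental class with the Euler class.}
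\end{equation}
Indeed, the localized Euler class gives an element of the top homology of $Z$. That group is the Borel--Moore homology of $Z^\circ$, where the claim is local.

\subsection{The line bundle}
Put $d=b\cdot\beta$. Linearize $\cO(d)\to\PP^1$ so that its fiber at $0$ has equivariant Chern class $0$. Its fiber at $\infty$ then has class $-du$. Let $\mathcal U\subset\cN_\beta\times\PP^1$ be the open set of pairs $(x,z)$ such that $z$ is not a bubble point of $x$.

\begin{lemma}\label{lem:line}
There is an $S^1$-equivariant Hermitian line bundle $\mathbb L$ on $\cN_\beta$ and an equivariant unitary isomorphism $L_{v(z)}\cong\mathbb L_x\otimes\cO(d)_z$ over $\mathcal U$.
\end{lemma}

\begin{proof}
Choose a unitary connection on $L$ and an invariant one on $\cO(d)$, with Chern forms $\tau$ and $\tau_0$. For $x\in\cN_\beta$, restrict $\tau$ to the current of $x$, push forward to $\PP^1$, and subtract $\tau_0$. The result is a measure
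\[
\mu_x=v^*\tau-\tau_0+\sum_i d_i\delta_{z_i}
\]
of total mass zero, where the $z_i$ are the bubble points and the $d_i$ are integers. Let $\alpha_x$ be the coexact $1$-form with $d\alpha_x=\mu_x$. Add $2\pi i\alpha_x$ to the connection on $v^*L\otimes\cO(-d)$. Away from the $z_i$ the result is flat, and it has trivial holonomy because $d_i\in\Z$. Let $\mathbb L_x$ be its line of parallel sections.

Suppose $x_j\to x$. Then $\mu_{x_j}\to\mu_x$ as distributions, and the principal components converge smoothly away from the bubble points of $x$. By elliptic regularity, so do the forms $\alpha_{x_j}$. Parallel transport is therefore continuous in $x$, and it glues the bundles $L_{v(z)}\otimes\cO(-d)_z$ to a line bundle.
\end{proof}

Put $\lambda=c_1^{S^1}(\mathbb L)$. Multiply $\sigma(v(z))$ by a continuous invariant function on $\cN_\beta\times\PP^1$ which is positive exactly on $\mathcal U$, and extend by zero. This gives a continuous section $\hat\sigma$ of $\mathbb L\boxtimes\cO(d)$. It vanishes exactly where $v(z)\in D$ or $z$ is a bubble point.

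\begin{lemma}\label{lem:qst}
The class of \eqref{eq:qst} modulo $p$ is $\ev_*\big((\lambda^p-u^{p-1}\lambda)\cap[\cN_\beta/\mu_p]\big)$.
\end{lemma}

\begin{proof}
Restricting $\hat\sigma$ to $z\in\mu_p$ gives a $\mu_p$-equivariant section of $\mathbb L\otimes\bigoplus_{\zeta\in\mu_p}\cO(d)_\zeta$. A bubble tree at some $\zeta$ removes one incidence condition, of codimension $2$, and costs codimension $4$ by \eqref{eq:codim}. So \eqref{eq:euler} applies. The direct sum is the regular representation of $\mu_p$. Hence the Euler class is $\prod_{j=0}^{p-1}(\lambda+ju)$, which is $\lambda^p-u^{p-1}\lambda$ modulo $p$.
\end{proof}

\subsection{Powers of $\lambda$}
Let $I_{k,l}$ be the operator whose $q^\beta$ coefficient is the integral correspondence
\[
\ev_*\big(\lambda^k(\lambda-du)^l\cap[\cN_\beta/S^1]\big)\in H_*(\C P^r\times X\times X;\Z).
\]
It acts on $H^*(X)[u]/u^{r+1}$ with any coefficients. Let $I_{k,l}$ act linearly over the Novikov ring.

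\begin{lemma}\label{lem:I}
We have $I_{k,l}=I_{0,l}\circ I_{k,0}$. Moreover $I_{0,0}=1$ and $I_{0,1}=\M_b$.
\end{lemma}

\begin{proof}
Choose generic equivariant maps $y_i:B\to\PP^1$, of which $k$ take values near $0$ and $l$ near $\infty$. Choose submanifolds $D_i$ dual to $b$ in general position. The conditions $v(y_i(e))\in D_i$ are cut out by sections $\hat\sigma_i(\cdot,y_i)$ of line bundles with Chern classes $\lambda$ and $\lambda-du$ respectively. A bubble tree at a point where $j$ of the $y_i$ meet removes $j$ conditions, of total codimension $2j$. That coincidence has codimension $2j-2$ in $B$ if the point is not $0$ or $\infty$, and $2j$ if it is. By \eqref{eq:codim}, the net codimension is at least $2$ in both cases. So by \eqref{eq:euler}, $I_{k,l}$ is the ordinary pseudocycle count of spheres satisfying these incidence conditions, in a family over $\C P^r$. In particular, it is independent of $(J,\nu)$.

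Pinch $\PP^1$ along an invariant circle separating the two groups of points. This degeneration is $S^1$-equivariant, so it takes place in the family over $\C P^r$. The composition law for Gromov--Witten pseudocycles \cite{RT,MS}, with parameters in this compact base, gives the first identity.

For $\beta=0$ we may take $\nu=0$, which gives the classical terms of the other two identities. Let $\beta\ne0$. Let $Y\subset X\times X$ be the compact set of pairs of points lying on a $J$-holomorphic genus zero stable map of class $\beta$. By semi-positivity, $Y$ has dimension at most $\delta=2n+2c_1(\beta)-2$. Hence the homology in degrees above $\delta$ of a small neighborhood of $Y$ maps to zero in $X\times X$. For small $\nu$, the evaluation map lands in $\C P^r$ times this neighborhood.

The $q^\beta$ term of $I_{0,0}$ has dimension $2r+\delta+2$, so it vanishes. That of $I_{0,1}$ has dimension $2r+\delta$, so it is the product of $[\C P^r]$ with a class in $X\times X$. We compute this class over a point of $\C P^r$, where it is the three-point invariant defining $\M_b$.
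\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steenrod}]
Since $\lambda^{k+1}=\lambda^k(\lambda-du)+du\,\lambda^k$, Lemma \ref{lem:I} gives
\[
I_{k+1,0}=I_{k,1}+u\,\partial_bI_{k,0}=\M_bI_{k,0}+u\,\partial_bI_{k,0}.
\]
By induction, $I_{k,0}\,\alpha=(u\nabla_b)^k\alpha$ for all $\alpha\in H^*(X;\F_p)$. The space $\cN_\beta/\mu_p$ is the pull-back of $\cN_\beta/S^1$ along the circle bundle $B/\mu_p\to\C P^r$. So Lemma \ref{lem:qst} gives
\[
Q\Sigma_b\,\alpha=(I_{p,0}-u^{p-1}I_{1,0})\,\alpha=u^p(\nabla_b^p-\nabla_b)\,\alpha .
\]
Both $Q\Sigma_b$ and $\psi_b$ are linear over $\Lambda_{\F_p}[u]\langle\theta\rangle$, and $r$ was arbitrary.
\end{proof}

\appendix
\section{$p$-adic integrality of the classical factors}

We use the notation of Section 3, and put $y=e^{-x}$. An integral symmetric polynomial of degree $j$ in the classes $e^{-x_i}-1$ lies in $K$ and has weight $\ge j$.

\begin{lemma}\label{lem:Ck}
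Fix a positive integer $k$ prime to $p$. For large $N$, the element $C_k$ of \eqref{eq:Ck} is integral modulo $\cG_n$.
\end{lemma}

\begin{proof}
The argument is Dwork's; a similar treatment of Pochhammer symbols appears in \cite{GSWZ}. For a function $f$ of $y$, let $\Sigma f$ be \eqref{eq:sum} with $f_\lambda(x)=f(\lambda e^{-x})$. We ignore terms of degree $\le1$ in $x$. Let $G(y)=(1-y^k)/(1-y)$, a unit of $\Z_p[[y-1]]$. Then $\log C_k=(\Sigma\log G)(TX)$.

The series $\nu=p^{-1}\log\big(G(y)^p/G(y^p)\big)$ lies in $\Z_p[[y-1]]$. From $\prod_{\lambda^p=1}G(\lambda y)=G(y^p)$ we get $\sum_{\lambda^p=1}\nu(\lambda y)=0$. So $\nu=\int y^a\,d\nu(a)$ for a $\Z_p$-valued measure on $\Z_p^\times$. Put
\[
f(y,t)=\int_{\Z_p^\times}(y^a-1)\frac{t^a}{1-t^a}\,d\nu(a)\ \in\ (t-1)^{-1}\Z_p[[y-1,t-1]].
\]
Then $f(y,t)-f(yt^N,t)=\sum_{i=1}^N\nu(yt^i)$, so $f=\Sigma\nu$. The operation $\Sigma$ turns the substitution $y\mapsto y^p$ into $(y,t)\mapsto(y^p,t^p)$. Iterating $\log G=\nu+p^{-1}\log G(y^p)$, we obtain for $N=p^s$
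\[
\Sigma\log G=\sum_{i<s}p^{-i}f(y^{p^i},t^{p^i})+N^{-1}(\Sigma\log G)_1\big(Nx,\log(1+\eta)\big).
\]
Only the powers $x^j$ with $j\ge2$ matter in the last term, and they carry a factor $N^{j-1}$. Modulo terms of order $\ge n$, the finitely many coefficients of this term in $x$ and $\eta$ thus tend to zero as $N\to\infty$. Its exponential is therefore integral modulo $\cG_n$ for large $N$.

Let $\mathcal E$ be the $p$-adic completion of $O[1/(t-1)]$. The ring $K\otimes\mathcal E$ has the Frobenius lift $\phi=\Psi^p\otimes(t\mapsto t^p)$. The class $\mathbf f=f(TX,t)$ lies in $K\otimes\mathcal E$ and has weight $\ge2$, so $p^{-i}\phi^i\mathbf f\to0$. Put $\mathbf e=\exp\sum_{i\ge0}p^{-i}\phi^i\mathbf f$. Then
\[
\mathbf e^p/\phi(\mathbf e)=\exp(p\mathbf f)\in1+pK\otimes\mathcal E .
\]
It follows that $\mathbf e\in K\otimes\mathcal E$. To see this, suppose $\mathbf e$ is a unit of $K\otimes\mathcal E$ times $1+\mathbf e'$, where $\mathbf e'$ has weight $\ge j\ge2$. The congruence shows that $1-p^{j-1}(t\mapsto t^p)$ sends the weight $j$ part of $\mathbf e'$ into the lattice. That part therefore lies in the lattice, and we can proceed to $j+1$.

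For large $s$, the element $\exp\sum_{i<s}p^{-i}\phi^i\mathbf f$ consequently lies in $K\otimes\mathcal E$ as well. Its coordinates lie in $O[1/p,1/\eta]\cap\mathcal E=O[1/\eta]$.
\end{proof}

\begin{lemma}\label{lem:C}
For each $N=p^s$ there is a multiplication operator $C\in\fB$ with the following properties.
\begin{enumerate}
\item At each $\zeta\in\mu_N\setminus\{1\}$, it agrees with $\Theta_{\zeta^p}(pw)^{-1}\Theta_\zeta(w)$ up to terms of order $\ge n$.
\item Its order zero part at $t=1$ tends to $\prod_i\Gamma_p(x_i/w)$ as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S(x)=\sum\log(1-t^ae^{-x})$, summed over $0<a<N$ with $p\nmid a$. For $l\ge1$ we have $S^{(l)}(0)\in(t-1)^{-l}O$. Write $\td(x)=\sum b_ix^i$. At $\zeta\ne1$, modulo terms of degree $\le1$ in $x$,
\[
\vartheta_\zeta(x,w)-\vartheta_{\zeta^p}(x,pw)=\big(1-e^{-Nw\partial_x}\big)^{-1}S=\sum_{j\ge2,\ i\ge0}b_i\,\log(1+\eta)^{i-1}\,S^{(i+j-1)}(0)\,\frac{x^j}{j!}.
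\]
Expand $\log(1+\eta)^{i-1}=\sum_{l\ge0}c_{il}\,\eta^{i+l-1}$ and keep only the terms with $i+l\le n$. Call the result $h(x)$, and put $C=\exp h(TX)$. The discarded terms have order $>n$ at $\zeta\ne1$, which proves (1).

We show that $C\in\fB$. Consider the power series whose $l$-th coefficient has valuation $\ge-\lfloor l/(p-1)\rfloor$ and whose constant term is $1$. They form a group, which contains $(e^x-1)/x$, $\td(x)$ and $\log(1+x)/x$. Expand $x$ in powers of $y-1$. Then $h$ is an $O$-linear combination of terms $c\,(y-1)^j\eta^{-j}\xi^r$ with
\[
j\ge2,\qquad r=j-1+i',\qquad i'\ge0,\qquad \val_p(c)\ge-\Big\lfloor\frac{j-1}{p-1}\Big\rfloor-\Big\lfloor\frac{i'}{p-1}\Big\rfloor .
\]
It suffices to check \eqref{eq:B} for the divided powers of these terms, whose coefficients are $c^e/e!$. Recall that $\val_p(e!)\le(e-1)/(p-1)$ and $\kappa\ge1/(p-1)$.

If $i'=0$, then $r<j$ and $\val_p(c)\ge-\kappa r+1/(p-1)$. This is clear for $r<p-1$, where $c$ is integral, and for $r\ge p-1$ it follows from $(r+1)(p-1)\le rp$. Hence $\val_p(c^e/e!)\ge-\kappa re$.

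If $i'\ge1$, then $r\ge j$ and $\val_p(c)\ge-\kappa(r-1)$. For $r<p$ both floors vanish, and for $r\ge p$ it follows from $r(p-1)\le p(r-1)$. Hence $\val_p(c^e/e!)\ge-\kappa(re-1)$.

So the coefficient of $(y-1)^j$ in $\exp h$ lies in $\fB_j$. Taking the product over the Chern roots gives $C\in\fB$.

Finally, at $t=1$ the order zero part of $h$ is $\sum_{i\le n}b_i(Nw\partial_x)^{i-1}\sum_a\log(x-aw)$. Put $\tau=-x/w$. Up to a constant, the functional equation of $\Gamma_p$ gives
\[
\sum_a\log(x-aw)=\log\Gamma_p(\tau+N)-\log\Gamma_p(\tau).
\]
The function $\log\Gamma_p$ is analytic near $0$, and $Nw\partial_x=-N\partial_\tau$. As $N\to\infty$, the terms with $i\ge1$ therefore tend to zero coefficientwise, and the term with $i=0$ tends to $-\log\Gamma_p(\tau)$, modulo terms of degree $\le1$. Since $\log\Gamma_p$ is odd, the limit is $\log\Gamma_p(x/w)$. This proves (2).
\end{proof}

\end{document}
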